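\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Exa}[The]{Example}

\begin{document}

\title[Level sets without splitting]{Level sets without splitting: implicit function theorem and coarea formula in stratified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
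\maketitle
\tableofcontents

\section{Introduction}

In a stratified group, the natural substitutes for submanifolds are the level sets of mappings that are differentiable in the sense of Pansu \cite{Pan}, in short P-differentiable. These sets may be fractal from the Euclidean viewpoint, so that classical tools determine neither their topology nor their measure.

The basic structure result is the implicit function theorem of Magnani \cite{Mag13}. Let $f$ be a continuously P-differentiable mapping between stratified groups $\G$ and $\M$, and let $\iota$ be the step of $\G$. If $Df(\overline x)$ is surjective and its kernel $N$ has a complementary homogeneous subgroup, then the level set through $\overline x$ is locally the intrinsic graph of a $1/\iota$-H\"older mapping defined on $N$. The splitting assumption is a serious restriction. It fails for all mappings from the Heisenberg group $\He^n$ to $\R^k$ with $n<k\leq2n$, and for the projection of any noncommutative $\G$ onto its quotient by the last layer.

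The purpose of this paper is to remove that assumption, both from the topological and from the measure-theoretic theory of level sets. Throughout, $\G$ and $\M$ are arbitrary stratified groups, with homogeneous distances $d$ and $\rho$ and Hausdorff dimensions $Q$ and $P$. Taking $\M$ stratified loses nothing, since a graded quotient of a stratified group is stratified. We use exponential coordinates, where $|\cdot|$ is a Euclidean norm and $dx$, $dm$ are Lebesgue measures.

\begin{The}[Implicit Function Theorem]\label{IFT}
Let $\Omega\subset\G$ be open, let $f:\Omega\to\M$ be continuously P-differentiable and assume that $L=Df(\overline x)$ is surjective. Then there is a homeomorphism $\Phi$ from an open neighbourhood $U$ of $e$ onto an open neighbourhood of $\overline x$, such that $\Phi(e)=\overline x$ and
\begin{equation}\label{normal}
f(\Phi(x))=f(\overline x)\,L(x)\qquad\text{for every }x\in U.
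\end{equation}
In particular, all level sets of $f$ in $\Phi(U)$ are topological manifolds, and $\Phi$ maps $U\cap\ker L$ onto the one through $\overline x$. Moreover, the following hold.
\begin{enumerate}
\item $\Phi$ is P-differentiable at $e$ and $D\Phi(e)=\Id$.
\item For every $\ep\in(0,1)$ there is $C_\ep$ such that, for all $x,y\in U$,
\begin{equation}\label{holder}
C_\ep^{-1}\,d(\Phi(x),\Phi(y))^{\iota+\ep}\leq|x-y|\leq C_\ep\, d(\Phi(x),\Phi(y))^{1-\ep}.
\end{equation}
If $Df$ is H\"older continuous, then $\ep=0$ is allowed.
\item If $\ker L$ has a complementary homogeneous subgroup $H$, then $\Phi$ can be chosen with $\Phi(x)\in\overline x\,xH$ for all $x\in U$.
\end{enumerate}
\end{The}

The last item gives back the representation of the level set as an intrinsic graph. For $\ep=0$, estimate \eqref{holder} is the usual comparison between $d$ and the Euclidean distance. This endpoint is false in general, see Example~\ref{sharp}.

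Without splitting, level sets of mappings $\He^1\to\R^2$ were shown to be curves by Leonardi and Magnani \cite{LM} and by Kozhevnikov \cite{Koz11}, see also \cite{MST}. The closest result to Theorem~\ref{IFT} is in Kozhevnikov's thesis \cite{Koz15}. For general groups, he proves that level sets are Reifenberg flat, locally connected and of Hausdorff dimension $Q-P$. He also identifies their local topology when the kernel is one-dimensional and when $\G$ is a Heisenberg group.

Topology alone does not control the measure. Already for mappings $\He^1\to\R^2$, a level arc can have zero or infinite measure in its own dimension \cite{Koz11}. The statement one hopes for is the coarea formula, which concerns almost every level set. Assume that $s=Q-P>0$, the case $Q=P$ being the area formula \cite{Mag01}. Let $\psi^s$ be either the Hausdorff or the spherical measure of dimension $s$ in $(\G,d)$. The \emph{coarea factor} of a homogeneous homomorphism $L:\G\to\M$ is
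\[
\mathcal C(L)=\frac1{|B_1|}\int_\M\psi^s\big(B_1\cap L^{-1}(m)\big)\,dm ,
\]
where $B_1$ is the unit ball of $\G$ and $|B_1|$ is its Lebesgue measure. It vanishes when $L$ is not surjective.

\begin{The}[Coarea Formula]\label{coarea}
Let $E\subset\G$ be measurable and let $f:E\to\M$ be Lipschitz. Then
\begin{equation}\label{cf}
\int_E\mathcal C(Df(x))\,dx=\int_\M\psi^s\big(f^{-1}(m)\big)\,dm .
\end{equation}
\end{The}

The inequality $\geq$ in \eqref{cf} is due to Magnani \cite{Mag02}, and the validity of equality has been a problem since that paper. Equality was known for real-valued mappings \cite{Mag05}, for mappings $\He^n\to\R^k$ with $k\leq n$ \cite{Mag11}, for continuously P-differentiable mappings with split kernels \cite{JNV}, and under additional smoothness \cite{KV,Koz15,MST}. A reverse inequality, for Ahlfors regular level sets, is in \cite{Cor}. Recently, Antonelli and Young \cite{AY} proved the formula for Lipschitz mappings $\He^n\to\R^{2n}$, whose level sets are curves. They leave open the case of $\He^n\to\R^k$ with $n<k<2n$. Theorem~\ref{coarea} has no restriction on the groups, on the distances, or on the domain $E$.

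The proof also gives a measure-theoretic version of the intrinsic blow-up theorem of \cite{Mag13}. We set $T_{x,r}(y)=\delta_{1/r}(x^{-1}y)$.

\begin{The}[Blow-up of almost every level set]\label{blow}
Let $f$ be as in Theorem~\ref{coarea}. For a.e.\ $m\in\M$, the measure $\psi^s\res f^{-1}(m)$ is locally finite. Moreover, at $\psi^s$-a.e.\ $x\in f^{-1}(m)$ the differential $Df(x)$ exists, is surjective, and
\[
r^{-s}\,(T_{x,r})_\#\big(\psi^s\res f^{-1}(m)\big)\rightharpoonup\psi^s\res\ker Df(x)\qquad\text{as }r\to0^+ .
\]
\end{The}

Thus almost every level set is $\mathcal P$-rectifiable in the sense of Antonelli and Merlo, who proved this when the kernels are complemented \cite{AM}.

All three theorems come from one construction. We regularize $f$ at scale $r$ by the center of mass of Buser and Karcher \cite{BK}, which was used to mollify group-valued mappings by Kleiner, M\"uller and Xie \cite{KMX}. As $r$ varies, the smooth level sets of the regularized mapping are carried by a flow, in the manner of Moser's deformation argument \cite{Mos}. The velocity only has to lie in a \emph{linear} complement of the kernel, and such a complement always exists. The limit flow is injective for the same reason as in Reifenberg's theorem \cite{Rei}: the distortion at each scale is too small to compete with the change of scale.

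For the measure, the main point is a cancellation. The smooth level sets carry a natural left invariant form, whose rate of change along the flow is a trace. This trace vanishes when the differential respects the gradings, hence it is \emph{quadratic} in the deviation of $f$ from a homomorphism. We then prove that this deviation is square integrable over all points and scales. The idea of controlling level sets by a Dorronsoro-type estimate \cite{Dor,FO} is that of \cite{AY}. Here the estimate is needed for noncommutative targets, and for mappings that may have no Lipschitz extension.

Section~\ref{prel} fixes the notation and lists the results that we quote. Section~\ref{tech} introduces the regularization and the flow. Theorem~\ref{IFT} is proved in Section~\ref{secIFT}. Section~\ref{secsq} contains the square function estimate, and Section~\ref{seccoarea} the proofs of Theorems~\ref{coarea} and~\ref{blow}.

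\section{Preliminaries and definitions}\label{prel}

We identify each group with its Lie algebra through the exponential mapping, so that
\[
\G=V_1\oplus\cdots\oplus V_\iota,\qquad \M=W_1\oplus\cdots\oplus W_\upsilon,\qquad e=0,\qquad x^{-1}=-x .
\]
The projections onto the layers are $\pi_i$ and the dilations are $\delta_r$. A subspace is \emph{graded} if it is invariant under dilations, and a linear mapping is graded if it commutes with them. An \emph{h-homomorphism} is a group homomorphism that commutes with dilations. It is a graded linear mapping.

Open and closed balls are $B_{x,r}$ and $D_{x,r}$, and the center is omitted when it is $e$. Their diameter is $2r$. We write $d(x)=d(x,e)$, and $d_E$ for the distance from a set $E$. We fix scalar products that make the layers orthogonal, scaled so that $|z|\leq1$ on $B_1$. Recall that $d(x)$ is comparable to $\max_i|\pi_ix|^{1/i}$. On bounded sets, $|x-y|$ is comparable to $|x^{-1}y|$, and
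\[
C^{-1}|x-y|\leq d(x,y)\leq C|x-y|^{1/\iota}.
\]
Constants $C$ may change from line to line.

Vectors are also regarded as left invariant vector fields. The $X_j$ form an orthonormal basis of $V_1$, the $z_j$ are the corresponding coordinates, and $\nabla_Hh=(X_jh)_j$. For a mapping $g$ with values in $\M$ we set
\[
g^{x,r}(z)=\delta_{1/r}\big(g(x)^{-1}g(x\,\delta_rz)\big),\qquad
\nabla g(x)X=\frac{d}{d\tau}\Big|_{\tau=0}g(x)^{-1}g\big(x\,(\tau X)\big).
\]
If $g$ is defined near $x$, then it is \emph{P-differentiable} at $x$ when $g^{x,r}$ converges locally uniformly, as $r\to0^+$, to an h-homomorphism $Dg(x)$. For pointwise products we have
\begin{equation}\label{prod}
\nabla(gh)=\Ad_{h^{-1}}\nabla g+\nabla h .
\end{equation}

\subsection{Quoted results}
We use the following four analytic facts.

\emph{Mean value inequality} \cite[Theorem 1.2]{Mag13}. If $f$ is continuously P-differentiable near $e$ and $R>0$ is small, then
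\begin{equation}\label{omega}
\omega(r)=\sup\big\{|f^{x,t}(z)-Df(x)z| : x\in D_{2R},\ z\in B_4,\ 0<t\leq r\big\}
\end{equation}
tends to zero as $r\to0^+$. If $Df$ is H\"older continuous, then $\omega(r)=O(r^\alpha)$ for some $\alpha>0$.

\emph{Pansu's theorem} \cite{Pan,Mag01}. Let $f:E\to\M$ be Lipschitz on a measurable set. For a.e.\ $x\in E$ there is an h-homomorphism $Df(x)$ such that $\rho\big(f(x)^{-1}f(y),Df(x)(x^{-1}y)\big)=o(d(x,y))$ as $E\ni y\to x$.

\emph{Poincar\'e inequality} \cite{Jer}. For every $R$ there are $R'\geq R$ and $C$ such that $\int_{B_R}|h-h_{B_R}|\leq C\int_{B_{R'}}|\nabla_Hh|$ for every Lipschitz function $h$ on $(B_{R'},d)$. Here $h_{B_R}$ is the mean of $h$.

\emph{Littlewood--Paley inequality} \cite[Chapter 7]{FS}. For $\eta\in C_c^\infty(\G)$, set $\mathcal Q_\eta h(x,r)=\int h(x\,\delta_rz)\eta(z)\,dz$. If $\int\eta=0$, then $\mathcal Q_\eta$ is bounded from $L^2(\G)$ to $L^2(\G\times(0,\infty),dx\,dr/r)$.

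\subsection{Federer density}
Let $s>0$. Let $\cF$ be the family of closed sets if $\psi^s$ is the Hausdorff measure, and the family of closed balls if it is the spherical measure. In both cases the gauge is $(\diam S)^s$. For a Radon measure $\mu$ on $\G$ put
\[
\Theta(\mu)=\sup\{\mu(S): e\in S\in\cF,\ \diam S=1\}.
\]
The \emph{Federer density} of $\mu$ at $x$ is $\limsup_{r\to0^+}\Theta\big(r^{-s}(T_{x,r})_\#\mu\big)$. Suppose that on a Borel set $Y$ this density coincides with a Borel function $\theta:Y\to(0,\infty)$. Then
\begin{equation}\label{fed}
\mu\res Y=\theta\,\psi^s\res Y .
\end{equation}
This follows from \cite[2.10.17, 2.10.18]{Fed}, see also \cite{Mag15} and \cite[Section 2.2]{JNV}.

\begin{Lem}\label{theta}
Let $\lambda_k\rightharpoonup\lambda$ be Radon measures, where $\lambda(\delta_rS)=r^s\lambda(S)$ for all $r>0$ and all Borel sets $S$. Then $\Theta(\lambda_k)\to\Theta(\lambda)$.
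\end{Lem}
{\sc Proof.}
Any sequence of competitors $S_k$ subconverges in the Hausdorff distance to a competitor $S$. Along this subsequence, $\limsup\lambda_k(S_k)$ is at most the $\lambda$-measure of any compact neighbourhood of $S$. Hence $\limsup\Theta(\lambda_k)\leq\Theta(\lambda)$.

Conversely, a competitor $S$ lies in the interior of some $S'\in\cF$ whose diameter $c\geq1$ is as close to $1$ as we wish. Then $\delta_{1/c}S'$ is a competitor and $\liminf\lambda_k(\delta_{1/c}S')\geq\lambda(\delta_{1/c}S)=c^{-s}\lambda(S)$. $\Box$

\section{Technical lemmata}\label{tech}

\subsection{Regularization}
The next lemma describes the center of mass of \cite{BK,KMX}.

\begin{Lem}\label{bar}
For every compactly supported probability measure $\nu$ on $\M$ there is a unique point $a=\operatorname{bar}(\nu)$ with $\int a^{-1}y\,d\nu(y)=0$. It is a fixed polynomial function of finitely many moments of $\nu$. The mapping $\operatorname{bar}$ commutes with left translations and dilations, and $\operatorname{bar}(\nu)=e$ if $\nu$ is invariant under $y\mapsto-y$.
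\end{Lem}
{\sc Proof.}
By the Baker--Campbell--Hausdorff formula, $\pi_i(a^{-1}y)$ equals $\pi_iy-\pi_ia$ plus a polynomial in the components of $a$ and $y$ of degree less than $i$. So the equation is solved uniquely, layer by layer. The other claims follow from uniqueness. $\Box$
\medskip

Let $\F$ be the free stratified group of step $\max\{\iota,\upsilon\}$ with first layer $V_1$. Let $p:\F\to\G$ be the surjective h-homomorphism that extends the identity of $V_1$. Fix an even smooth probability density $\widetilde\ph$ on $\F$, and let $\ph$ be the density of its image under the linear mapping $p$. Then $\ph$ is even and smooth. We choose the support of $\widetilde\ph$ so small that both densities are compactly supported in the respective open unit balls.

\begin{Def}
Let $g$ be a continuous mapping from an open subset of $\G$ to $\M$, defined on $B_{x,r}$. We let $g_r(x)$ be the center of mass of the image of $\ph(z)\,dz$ under $z\mapsto g(x\,\delta_rz)$. For mappings defined on $\F$ we use $\widetilde\ph$, so that $(g\circ p)_r=g_r\circ p$.
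\end{Def}

The rest of this section applies to $\F$ as well as to $\G$.

\begin{Lem}\label{moll}
The mapping $(x,r)\mapsto g_r(x)$ is smooth, and $g_r\to g$ locally uniformly as $r\to0^+$. Furthermore, the following hold.
\begin{enumerate}
\item $(g^{x,r})_t(z)=\delta_{1/r}\big(g(x)^{-1}g_{rt}(x\,\delta_rz)\big)$.
\item If $g(x)=aL(x)$, with $a\in\M$ and $L$ an h-homomorphism, then $g_r=g$.
\item If $|g|,|g'|\leq C_0$ on $B_{R+2}$, then the $C^2$ norm of $(z,t)\mapsto g_t(z)-g'_t(z)$ on $B_R\times[1/2,2]$ is at most $C(R,C_0)\int_{B_{R+2}}|g-g'|$.
\end{enumerate}
\end{Lem}
{\sc Proof.}
By Lemma~\ref{bar}, $g_t(z)$ is a polynomial in finitely many integrals $t^{-Q}\int\mathbf p(g(y))\,\ph(T_{z,t}y)\,dy$, where $\mathbf p$ is a monomial. Derivatives in $(z,t)$ fall on the kernel. This gives smoothness, convergence and (3). Item (1) is the equivariance of the center of mass. For (2), write $g(x\,\delta_rz)=g(x)L(\delta_rz)$ and use that $\ph$ is even and $L\circ\delta_r$ is linear. $\Box$

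\subsection{The flow}
Let $u(x,r)\in\M$ be smooth on an open subset of $\G\times(0,\infty)$. Its \emph{normalized derivatives} are the linear mapping $A(x,r):\G\to\M$ and the vector $b(x,r)\in\M$ given by
\[
A=\delta_{1/r}\circ\nabla u(\cdot,r)\circ\delta_r,\qquad
b=\delta_{1/r}\big(u^{-1}\,r\partial_ru\big).
\]
Here $u^{-1}\partial_ru$ is the derivative carried to $e$ by left translation. For a vector-valued $h(x,r)$, we let $\nabla_rh$ be the linear mapping that sends $X\in\G$ to $(\delta_rX)h$, the derivative of $h$ along the left invariant field $\delta_rX$.

\begin{Lem}\label{jet}
Let $U(z,t)=\delta_{1/r}\big(a^{-1}u(x\,\delta_rz,rt)\big)$, where $a$, $x$, $r$ are fixed. Let $a'\in\M$ and let $L$ be an h-homomorphism. Suppose that the $2$-jets of $U$ and of $(z,t)\mapsto a'L(z)$ at $(z_0,1)$ differ by at most $\ep$, and that these jets and $z_0$ are bounded by $C_0$. Then, at the point $(x\,\delta_rz_0,r)$,
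\[
|A-L|+|b|+|\nabla_rA|+|\nabla_rb|\leq C(C_0)\,\ep .
\]
\end{Lem}
{\sc Proof.}
The normalized derivatives of $U$ at $(z,t)$ are those of $u$ at $(x\,\delta_rz,rt)$. So $A$, $b$, $\nabla_rA$, $\nabla_rb$ at $(x\,\delta_rz_0,r)$ are polynomials in $z_0$ and in the $2$-jet of $U$ at $(z_0,1)$. For the mapping $a'L$ they equal $L,0,0,0$. $\Box$
\medskip

Let $v(x,r)\in\G$ be smooth. A \emph{trajectory} of $v$ is a solution of
\[
r\,x(r)^{-1}\dot x(r)=\delta_r\,v(x(r),r).
\]
The derivative $r\,d/dr$ along trajectories is the operator $\cD h=r\partial_rh+(\nabla_rh)v$.

\begin{Lem}\label{flow}
If $Av+b=0$, then $u(x(r),r)$ is constant along trajectories. If a tangent vector is transported by the flow and $\xi(r)\in\G$ is its left translate to $e$, then $w=\delta_{1/r}\xi$ satisfies
\begin{equation}\label{lin}
r\dot\xi=\delta_r\big((\nabla_rv)w+[w,v]\big).
\end{equation}
\end{Lem}
{\sc Proof.}
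We have $u^{-1}\cD u=\delta_r(Av+b)$, which is the first claim. For a family of trajectories $x(r,\tau)$, put $\xi=x^{-1}\partial_\tau x$ and $V=x^{-1}r\partial_rx=\delta_rv$. The Maurer--Cartan equation reads $r\partial_r\xi=\partial_\tau V+[\xi,V]$, and this is \eqref{lin}. $\Box$

\section{Implicit Function Theorem}\label{secIFT}

{\sc Proof of Theorem~\ref{IFT}.}
After left translations, we may assume that $\overline x=e$ and $f(e)=e$. Let $H$ be a graded linear complement of $\ker L$. In case (3), we take the given subgroup. Let $\omega$ be as in \eqref{omega}.

\smallskip
{\bf Step 1}: {\em A deformation from $f$ to $L$.}
Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$. For $x\in D_{2R}$ and small $r$, define the following linear combination in exponential coordinates:
\[
u(x,r)=\chi(\delta_{1/r}x)\,L(x)+\big(1-\chi(\delta_{1/r}x)\big)f_r(x).
\]
We claim that its normalized derivatives satisfy
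\begin{equation}\label{ab}
|b|+|\nabla_rb|+|\nabla_rA|\leq C\omega(r),\qquad|A-L|\leq C\omega(r)+|Df(x)-L|.
\end{equation}
If $d(x)\geq2r$, then $u=f_r$ near $(x,r)$. By Lemma~\ref{moll}, $(f^{x,r})_t(z)$ is within $C\omega(r)$ of $Df(x)z$ in $C^2$ near $(e,1)$, and Lemma~\ref{jet} applies. If $d(x)<2r$, we write
\[
\delta_{1/r}\,u(\delta_rz,rt)=Lz+\big(1-\chi(\delta_{1/t}z)\big)\big((f^{e,r})_t(z)-Lz\big).
\]
This is within $C\omega(r)$ of $Lz$ in $C^2(B_2\times[1/2,2])$, and Lemma~\ref{jet} applies again.

Now reduce $R$, and choose $r_0\leq R/2$, so that $A|_H:H\to\M$ has a uniformly bounded inverse on $D_{2R}\times(0,r_0]$. Define
\[
v(x,r)=-\chi(\delta_{1/R}x)\,(A|_H)^{-1}b\in H,
\]
extended by zero to $\G\times(0,r_0]$. By \eqref{ab},
\begin{equation}\label{vsmall}
|v|+|\nabla_rv|\leq C\omega(r).
\end{equation}
We will reduce $r_0$ further, which does not affect $C$. Let $x(r)$ be the trajectory with $x(r_0)=x$. For each $r$, the mapping $x\mapsto x(r)$ is a diffeomorphism of $\G$, equal to the identity outside $B_{2R}$.

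\smallskip
{\bf Step 2}: {\em The limit mapping.}
Let $\Delta_r$ be the left invariant Riemannian distance defined by the norm $|\delta_{1/r}\,\cdot\,|$. By scaling, there is $c\in(0,1)$ such that
\[
d\leq c^{-1}r\,\Delta_r^{1/\iota}\ \text{ where }\Delta_r\leq1,\qquad d\geq cr\ \text{ where }\Delta_r\geq1 .
\]
Between the times $r/2$ and $r$, a trajectory has $\Delta_r$-length at most $C\omega(r)$. Summing over dyadic intervals, we get
\begin{equation}\label{disp}
d(x(t),x(r))\leq\gamma(r)\,r\quad\text{for }0<t\leq r,\qquad\text{where }\gamma(r)=C\omega(r)^{1/\iota}.
\end{equation}
We may assume that $\gamma(r_0)\leq c/4$. The limit $\Phi(x)=\lim_{r\to0^+}x(r)$ exists and is uniform. Thus $\Phi$ is continuous and equals the identity outside $B_{2R}$. It is surjective, since on $D_{2R}$ it is a uniform limit of homeomorphisms of this compact set.

\smallskip
{\bf Step 3}: {\em Injectivity and H\"older estimates.}
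With the notation of Lemma~\ref{flow},
\[
r\dot w=-\sum_i i\,\pi_iw+(\nabla_rv)w+[w,v].
\]
By \eqref{vsmall}, the quantity $r\,\frac d{dr}\log|w|$ lies between $-\iota-C\omega(r)$ and $-1+C\omega(r)$. Let $x\neq y$ and $h(t)=\Delta_t(x(t),y(t))$. Applying this bound to the lengths of curves, both for the flow and for its inverse, we obtain
\begin{equation}\label{dist}
e^{-W(t)}\,\frac{r_0}t\leq\frac{h(t)}{h(r_0)}\leq e^{W(t)}\Big(\frac{r_0}t\Big)^{\iota},\qquad W(t)=C\int_t^{r_0}\omega(l)\,\frac{dl}l .
\end{equation}
Since $\omega(l)\to0$, we have $e^{W(t)}\leq C_\ep t^{-\ep}$ for every $\ep>0$. In particular $h(t)\to\infty$ as $t\to0^+$.

If $h(r_0)>1$, then $d(x,y)\geq cr_0$, and \eqref{disp} gives $d(\Phi(x),\Phi(y))\geq cr_0/2$. For $x,y$ in a bounded set, \eqref{holder} is then clear.

Otherwise $h(t)=1$ for some $t\in(0,r_0]$. Then $ct\leq d(x(t),y(t))\leq t/c$, and \eqref{disp} shows that $d(\Phi(x),\Phi(y))$ is comparable to $t$. By \eqref{dist},
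\[
C_\ep^{-1}\,t^{\iota+\ep}\leq\Delta_{r_0}(x,y)\leq C_\ep\, t^{1-\ep}.
\]
On bounded sets $\Delta_{r_0}(x,y)$ is comparable to $|x-y|$, so \eqref{holder} follows. Hence $\Phi$ is a homeomorphism of $\G$. If $Df$ is H\"older continuous, then $W$ is bounded and we may take $\ep=0$.

\smallskip
{\bf Step 4}: {\em The normal form.}
Let $x\in U=B_{r_0}$. For $r>d(x)$ we have $u=L$ near $(x,r)$, so that $v(x,r)=0$. Therefore $x(r)=x$ for $r\geq d(x)$. This gives $\Phi(e)=e$. For $x\neq e$, estimate \eqref{disp} gives
\[
d(x(t),x)\leq\gamma(d(x))\,d(x)\qquad\text{for all }t\in(0,r_0].
\]
This proves (1). It also shows that the trajectory stays in $B_R$ and away from $e$. In $B_R$ we have $Av+b=0$, hence $u(x(t),t)=u(x,r_0)=L(x)$. For small $t$ the left-hand side is $f_t(x(t))$, which tends to $f(\Phi(x))$. This proves \eqref{normal}.

Finally, if $H$ is a subgroup, then trajectories are tangent to its left cosets, and $\Phi(x)\in xH$. $\Box$

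\begin{Exa}\label{sharp}
Kozhevnikov \cite[Th\'eor\`eme 1.1]{Koz11} constructs a continuously P-differentiable mapping $\He^1\to\R^2$ with a compact level arc of infinite $\mathcal H^2$ measure, along which the differential is surjective. By compactness, some point $\overline x$ of the arc has only neighbourhoods of infinite measure in the arc. Here $\iota=2$ and $\ker L$ is a line. The $1/2$-H\"older image of a Euclidean interval has finite $\mathcal H^2$ measure. So at $\overline x$ no parametrization satisfies the first inequality of \eqref{holder} with $\ep=0$.
\end{Exa}

\section{Square function estimate}\label{secsq}

In this section $E\subset\G$ is compact and $f:E\to\M$ is Lipschitz. A Lipschitz extension of $f$ may not exist. The following Whitney-type extension is enough for us.

\begin{Lem}\label{ext}
The mapping $f$ has an extension to $\G$, still denoted by $f$, such that for all $x,y\in\G$ and $1\leq i\leq\upsilon$
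\begin{equation}\label{wh}
\big|\pi_i\big(f(x)^{-1}f(y)\big)\big|\leq C\,d(x,y)\,\big(d(x,y)+d_E(x)\big)^{i-1}.
\end{equation}
\end{Lem}
{\sc Proof.}
Since $\G$ is doubling, there are a Whitney partition of unity $(\chi_k)$ on $\G\setminus E$ and points $y_k\in E$ with the following property. For $x\notin E$ and $r=d_E(x)$, at most $C$ of the $\chi_k$ are not identically zero on $B_{x,r/2}$. These are $C/r$-Lipschitz and satisfy $d(x,y_k)\leq Cr$. Define $f(x)$ to be the center of mass of the points $f(y_k)$ with weights $\chi_k(x)$.

Let $x'\in E$ be a nearest point to $x\notin E$. For $y\in B_{x,r/2}$, the point $G(y)=\delta_{1/r}(f(x')^{-1}f(y))$ is the center of mass of boundedly many points of a fixed bounded set, with weights $\chi_k(y)$. By Lemma~\ref{bar}, $G$ is bounded and $C/r$-Lipschitz for the Euclidean norm. Boundedness gives $\rho(f(x),f(x'))\leq Cd_E(x)$. The Lipschitz bound gives
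\[
\big|\delta_{1/r}\big(f(x)^{-1}f(y)\big)\big|=|G(x)^{-1}G(y)|\leq C\,d(x,y)/r ,
\]
which implies \eqref{wh} when $d(x,y)<d_E(x)/2$.

In the remaining case $d_E(x)+d_E(y)\leq5d(x,y)$. Passing through nearest points of $E$, we get $\rho(f(x),f(y))\leq Cd(x,y)$, and \eqref{wh} follows. $\Box$
\medskip

Next we need a form of Dorronsoro's theorem \cite{Dor,FO}. We include a short proof of the version that we use.

\begin{Lem}\label{dor}
Let $F:\G\to W_1$ be Lipschitz with compact support, let $\Lambda>0$ and set
\[
\beta(x,r)=\min_{c,\,\ell}\int_{B_\Lambda}\big|r^{-1}F(x\,\delta_rz)-c-\ell(\pi_1z)\big|\,dz ,
\]
where $c\in W_1$ and $\ell:V_1\to W_1$ is linear. Then $\beta\in L^2(dx\,dr/r)$.
\end{Lem}
{\sc Proof.}
We may assume that $F$ is scalar. Let $F_r=\mathcal Q_\ph F(\cdot,r)$. Each of $r\partial_rF_r$ and $r^2X_iX_jF_r$ has the form $\mathcal Q_\eta F$, with $\eta\in C_c^\infty(\G)$ independent of $F$. These expressions vanish if $F$ is replaced by $1$ or by $z_k$, because then $F_r=F$. Hence $\int\eta=\int z_k\eta=0$.

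As $\int\eta=0$, the function $\eta$ is the divergence of a compactly supported smooth vector field. Expand this field in a left invariant frame, whose elements are divergence free, and write the fields of the higher layers as commutators of horizontal ones. This gives $\eta=\sum_kX_k\eta_k$ with $\eta_k\in C_c^\infty(\G)$. Moreover $\int\eta_k=-\int z_k\eta=0$. Integrating by parts,
\[
r^{-1}\mathcal Q_\eta F=-\sum_k\mathcal Q_{\eta_k}(X_kF).
\]
By the Littlewood--Paley inequality, $\partial_rF_r$ and $rX_iX_jF_r$ belong to $L^2(dx\,dr/r)$. By Minkowski's inequality, so does
\[
r^{-1}(F_r-F)=\int_0^1(\partial_lF_l)|_{l=tr}\,dt .
\]
Applying the Poincar\'e inequality twice to $z\mapsto r^{-1}F_r(x\,\delta_rz)$, we find $\Lambda'$ such that
\[
\beta(x,r)\leq C\int_{B_{\Lambda'}}\Big(r^{-1}|F-F_r|+r\sum_{i,j}|X_iX_jF_r|\Big)(x\,\delta_rz)\,dz .
\]
Minkowski's inequality and the right invariance of $dx$ conclude the proof. $\Box$
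\medskip

For a linear mapping $A:\G\to\M$, its \emph{graded part} is $A^0=\sum_i\pi_iA\pi_i$.

\begin{Pro}\label{square}
Let $f$ be extended as in Lemma~\ref{ext}, and let $A,b$ be the normalized derivatives of $u(x,r)=f_r(x)$. Then
\[
\int_0^1\int_{\{d_E<5r\}}\big(|A-A^0|^2+|b|^2\big)\,dx\,\frac{dr}r<\infty .
\]
\end{Pro}
{\sc Proof.}
The horizontal part of $f$ is well approximated by linear mappings $V_1\to W_1$, but these need not extend to homomorphisms of $\G$. They do extend to $\F$, and this is the reason for introducing the free group.

Let $\widetilde B$ be the ball of radius $3$ about $e$ in $\F$, and let $\widetilde B'$ be the larger ball in the Poincar\'e inequality for $\widetilde B$. Choose $\Lambda$ with $p(\widetilde B')\subset B_\Lambda$. By \eqref{wh}, $\pi_1f$ is Lipschitz. Let $F$ be a compactly supported Lipschitz mapping equal to $\pi_1f$ on $\{d_E\leq\Lambda+5\}$, and let $\beta$ be as in Lemma~\ref{dor}.

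Fix $r\leq1$ and $x$ with $d_E(x)<5r$. Constants below do not depend on $x$ and $r$. Put
\[
g=f^{x,r},\qquad\gamma(z)=r^{-1}d_E(x\,\delta_rz).
\]
On $B_\Lambda$ we have $\gamma\leq\Lambda+5$, and \eqref{wh} gives
\[
\big|\pi_i\big(g(z)^{-1}g(z')\big)\big|\leq C\,d(z,z')\big(d(z,z')+\gamma(z)\big)^{i-1}.
\]
Therefore $g$ is bounded and Lipschitz from $(B_\Lambda,d)$ to $(\M,|\cdot|)$, and
\begin{equation}\label{contact}
\nabla g\,X_j=X_j(\pi_1g)+O(\gamma)\qquad\text{a.e.\ in }B_\Lambda .
\end{equation}
Choose $c$ and $\ell$ so that $w=\pi_1g-c-\ell\circ\pi_1$ satisfies $\int_{B_\Lambda}|w|=\beta(x,r)$. Since $\beta(x,r)\leq\int_{B_\Lambda}|\pi_1g|\leq C$, both $c$ and $\ell$ are bounded. So $w$ is bounded and Lipschitz.

We regard $w$ as a mapping into the group $\M$ and consider $\widehat g=g\,w^{-1}$. We have
\[
\Ad_w=\Id+O(|w|),\qquad\nabla(w^{-1})X_j=-X_jw+O(|w|).
\]
By \eqref{prod} and \eqref{contact}, the derivatives of $w$ cancel, and
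\[
\nabla\widehat g\,X_j=\ell(X_j)+O(|w|+\gamma).
\]
Let $\widetilde L:\F\to\M$ be the h-homomorphism that extends $\ell$. On $\widetilde B'$ define $k(z)=\widehat g(pz)\,\widetilde L(z)^{-1}$. This mapping is bounded and Lipschitz, and \eqref{prod} yields
\[
\nabla k\,X_j=\Ad_{\widetilde L(z)}\big(\nabla\widehat g(pz)X_j-\ell(X_j)\big)=O\big((|w|+\gamma)\circ p\big).
\]
Let $k_0$ be the mean of $k$ on $\widetilde B$. The Poincar\'e inequality on $\F$ and Fubini's theorem give
\[
\int_{\widetilde B}|k-k_0|\leq C\alpha,\qquad\text{where }\alpha=\beta(x,r)+\int_{B_\Lambda}\gamma .
\]
Since $g\circ p=k\,\widetilde L\,(w\circ p)$, it follows that $\int_{\widetilde B}|g\circ p-k_0\widetilde L|\leq C\alpha$. We now apply Lemmas~\ref{moll} and~\ref{jet} on $\F$. As $(g\circ p)_t=g_t\circ p$, we obtain
\[
|A(x,r)\circ p-\widetilde L|+|b(x,r)|\leq C\alpha .
\]
Composing with a graded linear right inverse of $p$, we see that $A(x,r)$ is within $C\alpha$ of a graded linear mapping. Hence $|A-A^0|+|b|\leq C\alpha$.

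By Lemma~\ref{dor}, it remains to integrate the contribution of $\gamma$, which is a Marcinkiewicz integral. By the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{align*}
\int_0^1\int_{\{d_E<5r\}}\Big(\int_{B_\Lambda}\gamma\Big)^2dx\,\frac{dr}r
&\leq C\int_0^1\int_{\{d_E<(\Lambda+5)r\}}\frac{d_E(y)^2}{r^2}\,dy\,\frac{dr}r\\
&\leq C\,\big|\{d_E<\Lambda+5\}\big|<\infty .\qquad\Box
\end{align*}

\section{Coarea formula and blow-up}\label{seccoarea}

Let $s=Q-P>0$. Until the last subsection, $E$ is compact, $f:E\to\M$ is Lipschitz, and $f$ is extended to $\G$ by Lemma~\ref{ext}. The first lemma is a special case of the coarea inequality of \cite{Mag02}.

\begin{Lem}\label{null}
For every measurable $Z\subset E$ we have
\[
\int_\M^*\psi^s\big(Z\cap f^{-1}(m)\big)\,dm\leq C|Z| .
\]
This upper integral vanishes if at each $x\in Z$ the extension $f$ is P-differentiable and $Df(x)$ is not surjective.
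\end{Lem}
{\sc Proof.}
Let $O\supset Z$ be open and bounded. For $x\in Z$ and small $r$ we have $|f(D_{x,5r})|\leq c\,r^P$. By \eqref{wh}, this holds with a fixed $c$ in general. In the second case it holds with any $c>0$.

Choose disjoint balls $D_{x_i,r_i}\subset O$ with this property, such that $r_i<\tau$ and the balls $D_{x_i,5r_i}$ cover $Z$. The size $10\tau$ approximation of $\psi^s(Z\cap f^{-1}(m))$ is at most $\sum_i(10r_i)^s\mathbf 1_{f(D_{x_i,5r_i})}(m)$. The integral of this sum is at most $Cc\,|O|$. Let $\tau\to0$ and use Fatou's lemma. $\Box$

\subsection{Regular pieces}

\begin{Def}
A compact set $K\subset E$ is a \emph{regular piece} if the following hold.
\begin{enumerate}
\item For $x\in K$, the mappings $f^{x,r}$ converge to $L_x=Df(x)$ locally uniformly as $r\to0^+$, and the convergence is uniform with respect to $x$.
\item $x\mapsto L_x$ is continuous on $K$.
\item There is a graded subspace $H\subset\G$ such that $L_x|_H:H\to\M$ is a linear isomorphism for every $x\in K$.
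\end{enumerate}
\end{Def}

Fix a regular piece $K$ and set $n=\dim\G-\dim\M$. Let $\varpi$ be the left invariant $n$-form whose value at $e$ is the volume form of $H^\perp$ composed with the orthogonal projection onto $H^\perp$. It vanishes when one of its arguments lies in $H$. Since $H$ has homogeneous dimension $P$, we have $\delta_r^*\varpi=r^s\varpi$. On every $n$-dimensional submanifold, $\varpi$ induces a measure $|\varpi|$.

Let $u$ be a smooth mapping into $\M$ such that $\nabla u|_H$ is invertible. The wedge product of $\varpi$ with the pull-back of $dm$ is $\pm\det(\nabla u|_H)\,dx$. By Fubini's theorem, for Borel $h\geq0$,
\begin{equation}\label{smooth}
\int_\M\int_{u^{-1}(m)}h\,d|\varpi|\,dm=\int h\,\big|\det(\nabla u|_H)\big|\,dx .
\end{equation}

For $x\in K$, let $\lambda_x$ be the measure $|\varpi|$ on $\ker L_x$. It is the Haar measure of $\ker L_x$ that projects to the Lebesgue measure of $H^\perp$. So it is $s$-homogeneous and depends continuously on $x$. By Lemma~\ref{theta}, $\theta(x)=\Theta(\lambda_x)$ is continuous on $K$, and clearly $0<\theta<\infty$. The Federer density of $\lambda_x$ equals $\theta(x)$ at every point of $\ker L_x$. Therefore \eqref{fed}, left invariance and \eqref{smooth} give
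\begin{equation}\label{linear}
\lambda_x=\theta(x)\,\psi^s\res\ker L_x,\qquad\mathcal C(L_x)=\frac{|\det(L_x|_H)|}{\theta(x)} .
\end{equation}

\begin{Pro}\label{piece}
Let $K$ be a regular piece and let $S_m=K\cap f^{-1}(m)$. Then
\[
\int_\M\psi^s(S_m)\,dm=\int_K\mathcal C(L_x)\,dx .
\]
Moreover, for a.e.\ $m$ and $\psi^s$-a.e.\ $x\in S_m$, the measures $r^{-s}(T_{x,r})_\#(\psi^s\res S_m)$ converge weakly to $\psi^s\res\ker L_x$.
\end{Pro}
{\sc Proof.}
Let $A,b$ be the normalized derivatives of $f_r$. For $r_0\leq1$ set
\[
\cR=\{(y,r): 0<r<r_0,\ d_K(y)<5r\}.
\]
By Lemmas~\ref{moll} and~\ref{jet}, there is a nondecreasing function $\ep(r)$, tending to zero with $r$, such that
\begin{equation}\label{close}
|A(y,r)-L_x|+|b(y,r)|\leq\ep(r)\qquad\text{if }x\in K\text{ and }d(x,y)<5r .
\end{equation}
We choose $r_0$ so small that $A|_H$ and $A^0|_H$ have uniformly bounded inverses on $\cR$. On $\cR$ we define
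\[
v=-(A|_H)^{-1}b\in H,\qquad\Pi_A=\Id-(A|_H)^{-1}A .
\]
Then $|v|\leq C|b|\leq C\ep(r)$, and $\Pi_A$ is the projection onto $\ker A$ along $H$.

Let $\sigma^r_m$ be the measure $|\varpi|$ on the manifold $\{y:(y,r)\in\cR,\ f_r(y)=m\}$. Dilations have the same determinant on $H$ and on $\M$, so \eqref{smooth} becomes
\begin{equation}\label{slice}
\int_\M\sigma_m^r(h)\,dm=\int_{\{d_K<5r\}}h\,\big|\det(A|_H)\big|\,dy .
\end{equation}

\smallskip
{\bf Step 1}: {\em The variation of the measure is quadratic.}
By Lemma~\ref{flow}, the local flow of $v$ maps level sets of $f_t$ to level sets of $f_r$, with the same value. Let $\xi_1,\ldots,\xi_n$ be a transported basis of their tangent spaces. Then the vectors $w_i=\delta_{1/r}\xi_i$ form a basis of $\ker A$.

Since $v$ takes values in $H$, so does $\nabla_rv$. Hence \eqref{lin} gives $r\dot\xi_i=-\delta_r\Pi_A[v,w_i]$ modulo $H$. As $\varpi$ annihilates $H$, we conclude that
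\[
r\frac d{dr}\,\varpi(\xi_1,\ldots,\xi_n)=q\;\varpi(\xi_1,\ldots,\xi_n),\qquad\text{where }q=-\tr(\Pi_A\circ\ad_v).
\]
Consequently, let $h$ be smooth on $\cR$, with compact support in $\cR$ over each compact interval of times. Then
\begin{equation}\label{transport}
r\frac d{dr}\,\sigma^r_m(h)=\sigma_m^r(\cD h+qh).
\end{equation}

The projection $\Pi_{A^0}$ preserves each layer, whereas $\ad_v$ maps each layer into the sum of the higher ones. Therefore $\tr(\Pi_{A^0}\circ\ad_v)=0$, and
\[
|q|\leq C\,|\Pi_A-\Pi_{A^0}|\,|v|\leq C\,|A-A^0|\,|b| .
\]
By Proposition~\ref{square},
\begin{equation}\label{qint}
\int_\cR|q|\,dy\,\frac{dr}r<\infty .
\end{equation}

\smallskip
{\bf Step 2}: {\em The limit measures.}
Let $\kappa_0:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
\[
\kappa(y,r)=r^{-Q}\int\kappa_0\big(d_K(y')/r\big)\,\ph(T_{y,r}y')\,dy' .
\]
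This function is smooth. It equals $1$ where $d_K\leq r$ and $0$ where $d_K\geq4r$. Moreover $\cD\kappa$ is bounded, and it vanishes outside $\{r\leq d_K\leq4r\}$. The part of this set in $\cR$ has measure at most $\log4\cdot|\{d_K\leq4\}|$ with respect to $dy\,dr/r$. Define measures on $\G$ and on $\G\times(0,r_0)$ by
\[
\mu_m^r=\kappa(\cdot,r)\,\sigma^r_m,\qquad d\nu_m(y,r)=|\cD\kappa+q\kappa|\;d\sigma_m^r(y)\,\frac{dr}r .
\]
By \eqref{slice} and \eqref{qint}, the total masses $\|\nu_m\|$ satisfy
\begin{equation}\label{nu}
\int_\M\|\nu_m\|\,dm<\infty .
\end{equation}
For smooth $\zeta(y,l)$ and $0<t<r<r_0$, formula \eqref{transport} with $h=\kappa\zeta$ yields
\begin{equation}\label{bal}
\Big|\mu_m^r(\zeta)-\mu_m^t(\zeta)-\int_t^r\mu_m^l(\cD\zeta)\,\frac{dl}l\Big|\leq\int_{\G\times(t,r)}|\zeta|\,d\nu_m .
\end{equation}
Here $\mu^l_m$ acts on functions evaluated at time $l$.

Suppose that $\|\nu_m\|<\infty$. Taking $\zeta=1$ and fixing $r_1<r_0$, we get
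\[
\|\mu_m^t\|\leq\|\mu_m^{r_1}\|+\|\nu_m\|\qquad\text{for }t\leq r_1 .
\]
If $\zeta$ depends only on $y$, then $\cD\zeta=O(l)$, and \eqref{bal} shows that $\mu_m^t(\zeta)$ converges as $t\to0^+$. So $\mu_m^t$ converges weakly to a finite measure $\mu_m$. It is supported in $S_m$, because $f_t\to f$ locally uniformly.

The above bound on $\|\mu_m^t\|$ is integrable in $m$, by \eqref{slice} and \eqref{nu}. Also, $\kappa\,|\det(A|_H)|$ converges boundedly to $\mathbf 1_K(y)|\det(L_y|_H)|$ as $r\to0^+$. Dominated convergence in \eqref{slice} gives
\begin{equation}\label{disint}
\int_\M\mu_m(h)\,dm=\int_Kh(x)\,\big|\det(L_x|_H)\big|\,dx\qquad\text{for every }h\in C(K).
\end{equation}

From now on we fix $m$ such that $\|\nu_m\|<\infty$ and $\psi^s$-a.e.\ point of $S_m$ is a Lebesgue density point of $K$. By \eqref{nu} and Lemma~\ref{null}, almost every $m$ has these properties. We drop the index $m$.

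\smallskip
{\bf Step 3}: {\em A covering estimate.}
For $x\in S$, the mapping $T_{x,r}$ sends $\{f_r=m\}$ onto $\{(f^{x,r})_1=e\}$. By Lemma~\ref{moll}, $(f^{x,r})_1\to L_x$ in $C^1_{\rm loc}$, uniformly in $x$. By the classical implicit function theorem, on bounded sets the rescaled level sets are graphs over $\ker L_x$ that tend to zero in $C^1$. Since $\varpi$ is left invariant and $s$-homogeneous, for every $R$ we have
\begin{equation}\label{upper}
\mu^r(B_{x,Rr})\leq C_R\,r^s\qquad\text{for all $x\in S$ and $r\leq r(R)$.}
\end{equation}
If $x$ is also a density point of $K$, then $\kappa(\cdot,r)=1$ on $B_{x,Rr}$ for small $r$, so that
\begin{equation}\label{smoothblow}
r^{-s}(T_{x,r})_\#\mu^r\rightharpoonup\lambda_x .
\end{equation}

Fix $R_0$ with $\{|z|\leq2\}\subset B_{R_0}$. We claim that, for finitely many $x_i\in S$, sufficiently small radii $r_i$ and $0<t\leq\min r_i$,
\begin{equation}\label{cover}
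\mu^t\Big(\bigcup_iB_{x_i,r_i}\Big)\leq C\sum_ir_i^s+\nu\Big(\bigcup_iB_{x_i,R_0r_i}\times(0,2r_i)\Big).
\end{equation}
Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
\[
\zeta_i(y,l)=\vartheta\Big(|T_{x_i,r_i}y|^2-\frac l{r_i}\Big)\,\vartheta\Big(\frac l{r_i}\Big),\qquad\zeta=1-\prod_i(1-\zeta_i).
\]
Then $\zeta_i=1$ on $B_{x_i,r_i}\times(0,r_i]$, and $\zeta_i=0$ outside $B_{x_i,R_0r_i}\times(0,2r_i)$. On the intersection of the latter set with $\cR$,
\[
\cD\Big(|T_{x_i,r_i}y|^2-\frac l{r_i}\Big)\leq(C|v|-1)\,\frac l{r_i}\leq0 ,
\]
provided that the radii are small. So the first factor of $\zeta_i$ does not decrease along the flow, and
\[
\cD\zeta\geq-C\sum_i\mathbf 1_{B_{x_i,R_0r_i}\times[r_i,2r_i]} .
\]
Now apply \eqref{bal} with $r=2\max r_i$, where $\zeta(\cdot,r)=0$, and use \eqref{upper}. This proves \eqref{cover}.

The balls are open, so \eqref{cover} also holds with $\mu$ in place of $\mu^t$. A compact $\psi^s$-null subset of $S$ can be covered by finitely many balls centered in $S$, with $\sum r_i^s$ arbitrarily small. Since $\nu(\G\times(0,\tau))\to0$ as $\tau\to0$, such a set is $\mu$-null. By inner regularity,
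\begin{equation}\label{ac}
\mu\ll\psi^s\res S .
\end{equation}

\smallskip
{\bf Step 4}: {\em Blow-up.}
We first check that at $\psi^s$-a.e.\ $x\in S$
\begin{equation}\label{nudens}
\nu\big(B_{x,r}\times(0,r)\big)=o(r^s)\qquad\text{as }r\to0^+ .
\end{equation}
Consider the set where the upper limit of the ratio exceeds $c>0$. By the $5r$-covering lemma, its size $10\tau$ approximating measure is at most $Cc^{-1}\nu(\G\times(0,\tau))$. This tends to zero with $\tau$, which proves \eqref{nudens}.

Let $x\in S$ be a density point of $K$ where \eqref{nudens} holds. Let $R\geq1$, $\zeta\in C_c^\infty(B_R)$ and $\zeta_r=\zeta\circ T_{x,r}$. For small $r$ and $l\leq r$, estimates \eqref{cover} and \eqref{nudens} give $\mu^l(B_{x,Rr})\leq Cr^s$. Moreover $|\cD\zeta_r|\leq C\ep(r)\,l/r$ at time $l$. Letting $t\to0^+$ in \eqref{bal}, we obtain
\[
|\mu^r(\zeta_r)-\mu(\zeta_r)|\leq C\ep(r)\,r^s+C\nu\big(B_{x,Rr}\times(0,r)\big)=o(r^s).
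\]
Together with \eqref{smoothblow}, this shows that
\begin{equation}\label{mublow}
r^{-s}(T_{x,r})_\#\mu\rightharpoonup\lambda_x\qquad\text{for $\psi^s$-a.e.\ }x\in S .
\end{equation}

\smallskip
{\bf Step 5}: {\em Conclusion.}
By \eqref{mublow} and Lemma~\ref{theta}, the Federer density of $\mu$ equals $\theta(x)$ at all points of $S$ outside a Borel $\psi^s$-null set. This set is also $\mu$-null, by \eqref{ac}. Hence \eqref{fed} gives
\[
\mu_m=\theta\,\psi^s\res S_m\qquad\text{for a.e.\ }m .
\]
Taking $h=1/\theta$ in \eqref{disint} and using \eqref{linear}, we get the integral formula. Since $\theta$ is continuous and positive, the blow-up statement follows from \eqref{mublow} and \eqref{linear}. $\Box$

\subsection{Proof of Theorems~\ref{coarea} and~\ref{blow}}
The first statement is countably additive in $E$ and the second is local, so we may assume that $E$ is bounded. We extend $f$ by continuity to the compact set $\overline E$, and then to $\G$ by Lemma~\ref{ext}. The level sets in the two theorems are now $E\cap f^{-1}(m)$.

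Let $x$ be a density point of $E$ where Pansu's theorem applies. Then $d_E(y)=o(d(x,y))$ as $y\to x$. By \eqref{wh}, $\rho(f(y),f(y'))\leq Cd(y,y')$ whenever $y'\in\overline E$. Choosing $y'\in E$ with $d(y,y')=o(d(x,y))$, we see that the extension is P-differentiable at $x$, with the same differential.

Fix a basis of $\G$ made of vectors of the layers. A surjective h-homomorphism is an isomorphism on the span of some subset of this basis, and there are finitely many such spans. By the theorems of Lusin and Egorov, we obtain a partition
\[
E=Z_0\cup Z_1\cup\bigcup_{j\geq1}K_j .
\]
Here $|Z_0|=0$, the differential exists and is not surjective on $Z_1$, and the $K_j$ are regular pieces.

By Lemma~\ref{null}, for a.e.\ $m$ the set $E\cap f^{-1}(m)$ has finite $\psi^s$ measure and meets $Z_0\cup Z_1$ in a $\psi^s$-null set. In particular, it is $\psi^s$-measurable. Since $\mathcal C(Df)=0$ on $Z_1$, summing the formula of Proposition~\ref{piece} over $j$ proves \eqref{cf}.

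Finally, by \cite[2.10.19(4)]{Fed}, at $\psi^s$-a.e.\ $x\in K_j\cap f^{-1}(m)$ we have
\[
\psi^s\big(B_{x,r}\cap(E\setminus K_j)\cap f^{-1}(m)\big)=o(r^s).
\]
At these points the whole level set has the same blow-up as its part in $K_j$. Proposition~\ref{piece} then gives Theorem~\ref{blow}. $\Box$

\begin{thebibliography}{99}

\bibitem{AM} G. Antonelli, A. Merlo, \emph{On rectifiable measures in Carnot groups: representation}, arXiv:2104.00335.

\bibitem{AY} G. Antonelli, R. Young, \emph{Area of H\"older curves and coarea formula on the Heisenberg group}, arXiv:2605.15987.

\bibitem{BK} P. Buser, H. Karcher, \emph{Gromov's almost flat manifolds}, Ast\'erisque 81 (1981).

\bibitem{Cor} F. Corni, \emph{A reverse coarea-type inequality in Carnot groups}, Ann. Inst. Fourier 72 (2022), 155--185.

\bibitem{Dor} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.

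\bibitem{FO} K. F\"assler, T. Orponen, \emph{Dorronsoro's theorem in Heisenberg groups}, Bull. Lond. Math. Soc. 52 (2020), 472--488.

\bibitem{Fed} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FS} G. B. Folland, E. M. Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.

\bibitem{Jer} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986), 503--523.

\bibitem{JNV} A. Julia, S. Nicolussi Golo, D. Vittone, \emph{Area of intrinsic graphs and coarea formula in Carnot groups}, arXiv:2004.02520.

\bibitem{KV} M. Karmanova, S. Vodopyanov, \emph{A coarea formula for smooth contact mappings of Carnot--Carath\'eodory spaces}, arXiv:1106.4391.

\bibitem{KMX} B. Kleiner, S. M\"uller, X. Xie, \emph{Pansu pullback and rigidity of mappings between Carnot groups}, arXiv:2004.09271.

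\bibitem{Koz11} A. Kozhevnikov, \emph{Rugosit\'e des lignes de niveau des applications diff\'erentiables sur le groupe d'Heisenberg}, arXiv:1110.3634.

\bibitem{Koz15} A. Kozhevnikov, \emph{Propri\'et\'es m\'etriques des ensembles de niveau des applications diff\'erentiables sur les groupes de Carnot}, PhD thesis, Universit\'e Paris-Sud, 2015.

\bibitem{LM} G. P. Leonardi, V. Magnani, \emph{Intersections of intrinsic submanifolds in the Heisenberg group}, J. Math. Anal. Appl. 378 (2011), 98--108.

\bibitem{Mag01} V. Magnani, \emph{Differentiability and area formula on stratified Lie groups}, Houston J. Math. 27 (2001), 297--323.

\bibitem{Mag02} V. Magnani, \emph{On a general coarea inequality and applications}, Ann. Acad. Sci. Fenn. Math. 27 (2002), 121--140.

\bibitem{Mag05} V. Magnani, \emph{The coarea formula for real-valued Lipschitz maps on stratified groups}, Math. Nachr. 278 (2005), 1689--1705.

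\bibitem{Mag11} V. Magnani, \emph{Area implies coarea}, Indiana Univ. Math. J. 60 (2011), 77--100.

\bibitem{Mag13} V. Magnani, \emph{Towards differential calculus in stratified groups}, J. Aust. Math. Soc. 95 (2013), 76--128; arXiv:math/0701322.

\bibitem{Mag15} V. Magnani, \emph{On a measure-theoretic area formula}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 885--891.

\bibitem{MST} V. Magnani, E. Stepanov, D. Trevisan, \emph{A rough calculus approach to level sets in the Heisenberg group}, arXiv:1610.08873.

\bibitem{Mos} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{Pan} P. Pansu, \emph{M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989), 1--60.

\bibitem{Rei} E. R. Reifenberg, \emph{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

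\end{thebibliography}

\end{document}
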